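\documentclass[11pt,reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\mH}{\mathcal H}
\newcommand{\mL}{\mathcal L}
\newcommand{\mF}{\mathcal F}
\newcommand{\mD}{\mathcal D}
\newcommand{\mX}{\mathcal X}
\newcommand{\mY}{\mathcal Y}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Existence of projective planes self--shrinking by mean curvature
and of minimal projective planes in generic three--spheres}
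\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every closed non--orientable surface immersed in $\R^3$, in particular Boy's surface, is regularly homotopic to a self--shrinker of the mean curvature flow, and that the projective plane, the only closed surface with no minimal immersion in the round three--sphere, has infinitely many minimal immersions in a generic three--sphere.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper deals with the problem of deciding which closed surfaces can be immersed in $\R^3$ so as to move by homothety under the mean curvature flow. Such immersions, called \emph{shrinkers}, are the solutions of
\begin{equation}\label{shrinker}
\overline{\mathrm H}+x^\perp=0,
\end{equation}
where $\overline{\mathrm H}$ is the mean curvature vector. By Huisken's monotonicity formula~\cite{Hu}, they are the models for the singularities of the flow. They are also the minimal surfaces of the metric $e^{-|x|^2/2}|dx|^2$, and their theory runs parallel to that of minimal surfaces in the round sphere $S^3$.

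In the round $S^3$ the corresponding problem was solved by Lawson~\cite{La}: every closed surface admits a minimal immersion, with the single exception of the projective plane. The exception comes from Almgren's theorem~\cite{Al} that every immersed minimal two--sphere is an equator.

For shrinkers in $\R^3$, Brendle~\cite{Br} proved that the only embedded sphere is the round one. Other closed examples include Angenent's torus~\cite{An}, the immersed rotational spheres and tori of Drugan and Kleene~\cite{DK}, the surfaces of high genus in~\cite{Mo,KM} and the non--rotational torus recently found by Palasek~\cite{Pa} (see also the survey~\cite{DLN}). All of them are orientable. Non--orientable shrinkers are known in higher codimension: Lawson's surfaces are shrinkers in $\R^4$, as is the M\"obius band of Lee and Wang~\cite{LW}, whose stability is proved in~\cite{BLZ}, and the minimal embeddings in $S^4$ of Karpukhin, Kusner, McGrath and Stern~\cite{KKMS} are shrinkers in $\R^5$. To our knowledge, no closed non--orientable shrinker in $\R^3$ was known, and it was not known whether Lawson's exception persists, either for shrinkers or for metrics on $S^3$ close to the round one. We show that it does not.

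Let $N_k$ be the connected sum of $k\geq1$ copies of $\RP^2$. Our main results are the following two.

\begin{theorem}\label{thm:shrinker}
For every $k\geq1$, every immersion of $N_k$ in $\R^3$ is regularly homotopic, after a reparametrization, to a shrinker. Infinitely many pairwise non--congruent shrinkers occur in each class. In particular, there exist self--shrinking projective planes and Klein bottles in $\R^3$.
\end{theorem}

Recall that a metric is \emph{bumpy} if no closed immersed minimal surface has a nontrivial Jacobi field. By White's theorem~\cite{Wh}, bumpy metrics are generic in the $C^\infty$ topology.

\begin{theorem}\label{thm:bumpy}
For every bumpy metric on $S^3$ and every $k\geq1$, there exist infinitely many minimal immersions of $N_k$ with distinct images. In particular, there are metrics arbitrarily close to the round one that contain minimal projective planes.
\end{theorem}

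Both statements come from a local construction. Let $\Sigma$ be an immersed minimal two--sphere in a smooth Riemannian three--manifold, and let $L=\Delta_\Sigma+V$ be its Jacobi operator. The sphere $\Sigma$ is \emph{nondegenerate} if $L$ is invertible, and \emph{unstable} if $L\phi=\lambda\phi$ for some $\lambda>0$ and some function $\phi>0$.

\begin{proposition}\label{prop:main}
Let $\Sigma$ be nondegenerate and unstable, and let $k\geq1$. There is a sequence of minimal immersions of $N_k$, without branch points, whose images converge to $\Sigma$ in the Hausdorff distance and whose maximal curvature tends to infinity. Each of them contains $k$ M\"obius bands, disjoint in $N_k$, which are small perturbations of rescaled copies of a fixed immersed band or of its mirror image. The choice between the two can be prescribed for each band.
\end{proposition}

The equators of the round $S^3$ show that nondegeneracy cannot be dropped.

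\medskip

\emph{Strategy of the proof.}
We take many copies of $\Sigma$ and join them by small necks according to a tree, so that the result is the connected sum of the pieces. All the necks are catenoids except for $k$ of them, which are punctured projective planes.

First, we need such a neck. It must be a complete minimal projective plane in $\R^3$ whose ends are embedded and \emph{parallel}, and it must be nondegenerate. Minimal projective planes with embedded flat ends are due to Kusner~\cite{Ku} and Bryant~\cite{Bry}, and examples with catenoidal ends to Hamada and Kato~\cite{HaKa}. In Section~\ref{sec:cross} we use the spinor representation of Kusner and Schmitt~\cite{KS} to write down an example with fifteen parallel ends, and we compute its bounded Jacobi fields. In Section~\ref{sec:deform} we deform it, following P\'erez and Ros~\cite{PR}.

Second, in Section~\ref{sec:reduction} we reduce the problem to finding a critical point of a function $\mF$ of the sizes and positions of the necks. The use of the Green function of $L$ to match the sheets with the necks is the linearized doubling method of Kapouleas~\cite{Ka} and Kapouleas--McGrath~\cite{KM}. Chu and Stern~\cite{CS} observed that the matching conditions for a doubling are the critical point equations of a Coulomb--type energy, and studied its extremizers. We use a variational Lyapunov--Schmidt reduction (see~\cite{AM}), so that no nondegeneracy of the critical point is required.

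Third, $\mF$ must have a critical point at which the necks are small. In a doubling this is achieved by taking many necks, which produces high genus. Here we attach to a single sheet $m$ catenoids leading to $m$ \emph{different} sheets, which does not change the topology. Because $\Sigma$ is unstable, such a group of necks can be balanced at a size which is exponentially small in $m$, and it displaces the central sheet by the amount needed to hold a catenoidal end of the projective plane. This is the content of Section~\ref{sec:stars}. In Section~\ref{sec:critical} we find the critical point by a continuity argument.

\medskip

The surfaces we obtain have very large area, and the proof gives no information on the least entropy of a self--shrinking projective plane in $\R^3$. We also do not know whether there is one with the threefold symmetry of Boy's surface.

\section{A minimal projective plane with parallel ends}
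\label{sec:cross}

Let $s_1,s_2$ be rational functions of $w$, regarded as half--differentials $s_i\sqrt{dw}$ on the Riemann sphere (so their order at $\infty$ is that of $ws_i$). If they have no common zeros and the periods vanish, the formulas
\begin{equation}\label{spinor}
\pa(X^1+iX^2)=s_1^2\,dw,\qquad \pa(X^1-iX^2)=-s_2^2\,dw,\qquad \pa X^3=s_1s_2\,dw
\end{equation}
define a conformal minimal immersion $X$ in $\R^3$ away from the poles. We take
\begin{gather*}
\zeta=\sqrt{40}\,w^7,\qquad P=\zeta^2-15\zeta+240,\qquad Q=6\zeta^2+15\zeta+40,\\
s_1=\frac{\zeta-4}{wP},\qquad s_2=\frac{i\,\zeta(\zeta+10)}{10\,Q}.
\end{gather*}
Points of $\R^3$ are written as $(x,z)\in\R^2\times\R$, and $r=|x|$.

\begin{lemma}\label{lem:cross}
These data define a complete minimal immersion $X$ of the sphere minus $30$ points, invariant under $I(w)=-1/\bar w$. The quotient is $\RP^2$ minus $15$ points, and its ends are graphs $z=a_j\log r+h_j+O(1/r)$. After a dilation, seven of the numbers $a_j$ are equal to $2$, seven are equal to $-2$, and one is zero.
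\end{lemma}

\begin{proof}
The identities
\[
P+7\zeta P'=15(\zeta-4)^2,\qquad Q-P=5(\zeta-4)(\zeta+10),\qquad \zeta^2P(-40/\zeta)=40\,Q(\zeta)
\]
give, respectively,
\begin{equation}\label{forms}
s_1^2\,dw=-\frac1{15}\,d\Big(\frac1{wP}\Big),\qquad
s_1s_2\,dw=\frac i{350}\Big(\frac1P-\frac1Q\Big)d\zeta,\qquad
s_2(w)=\frac iw\,s_1\Big(-\frac1w\Big).
\end{equation}
Thus $w\mapsto-1/w$ exchanges $s_1^2dw$ with $-s_2^2dw$ and changes the sign of $s_1s_2dw$. The first two forms are exact. The third has real residues, because $P$ and $Q$ have negative discriminant. Hence $X$ is single valued. Since $s_1$ and $is_2$ have real coefficients, we also get $I^*dX=dX$. So $X\circ I-X$ is constant, and it is zero because $I$ is an involution.

The spinors have no common zeros and no common poles. The poles of $s_1$ are simple, they are $w=0$ and the $14$ zeros of $P$, and $I$ maps them onto the poles of $s_2$. At a pole of $s_1$, in a local coordinate $t$, one has $X^1+iX^2=c/t+O(1)$ with $c\neq0$, and $X^3=2\varrho\log|t|+O(1)$, where $\varrho$ is the residue of $s_1s_2dw$ and the remainders are harmonic. So the end is a graph with $a_j=-2\varrho$. By~\eqref{forms}, $\varrho=0$ at $w=0$, and $\varrho$ takes opposite nonzero values over the two roots of $P$.
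\end{proof}

\begin{remark}
It is stated in passing in~\cite[Section~19]{KS} that the embedded ends of a minimal projective plane must all be flat. The examples in~\cite{HaKa}, as well as~\eqref{forms}, show that this is not so.
\end{remark}

We call this surface the \emph{cross--cap}. Let $T_0=e_3$, $T_1=e_1$, $T_2=e_2$, and let $T_3$ be the generator of the rotations about the vertical axis.

\begin{lemma}\label{lem:nondeg}
The normal parts of $T_0,\dots,T_3$ form a basis of the space of bounded Jacobi fields of the cross--cap.
\end{lemma}

\begin{proof}
They are bounded. They are independent, because a tangent Killing field would induce a holomorphic vector field on the sphere with $30$ zeros. Let $uN$ be a bounded Jacobi field, lifted to the double cover, where $N$ is the unit normal. Then $u_{w\bar w}+|N_w|^2u=0$, and $u$ extends smoothly to the sphere.

\emph{Variation of the spinors.}
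Consider the equation $\bar v_w=u\,(X_{ww}\cdot N)/|X_w|^2$ for a vector field $v\,\pa_w$. Its right hand side is smooth also at the punctures, where $X_w$ has a double pole and $X_{ww}\cdot N$ has at most a double pole. Since $H^1(\mathbb{CP}^1,T\mathbb{CP}^1)=0$, there is a smooth solution on the sphere. The field $Y=uN+vX_w+\bar vX_{\bar w}$ then satisfies $Y_w\cdot X_w=0$. Differentiating, we get $Y_{w\bar w}\cdot X_w=0$, while $Y_{w\bar w}\cdot N=u_{w\bar w}+|N_w|^2u=0$. So $Y_w$ is holomorphic and tangent to the null cone at $X_w$. Therefore
\begin{equation}\label{varied}
\pa(Y^1+iY^2)=2Fs_1^2\,dw,\qquad \pa(Y^1-iY^2)=-2Hs_2^2\,dw,\qquad \pa Y^3=(F+H)s_1s_2\,dw,
\end{equation}
where $Fs_1$ and $Hs_2$ are holomorphic away from the punctures.

Near a pole of $s_1$, say $s_1=c/t+O(1)$, we have
\[
Y^1+iY^2=v(0)c^2t^{-2}+O(|t|^{-1}),\qquad Y^3=2\,\mathrm{Re}\big(v(0)c\,s_2(0)t^{-1}\big)+O(1).
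\]
As $Y$ is harmonic, this gives $Fs_1=-v(0)ct^{-2}+O(t^{-1})$ and $\pa_t Y^3=-v(0)c\,s_2(0)t^{-2}+O(1)$. It follows that $Hs_2$ is regular at $t=0$. Then $Y^1-iY^2$ contains no term $\log|t|$, and neither does its conjugate. The poles of $s_2$ are treated in the same way. Hence the pair $(F,H)$ is \emph{admissible}, in the following sense: $Fs_1$ and $Hs_2$ have poles only at the poles of $s_1$ and $s_2$ respectively, of order at most two, and the three forms in~\eqref{varied} have no residues.

The pair $(1,-1)$ is admissible, and so are the pairs $(vs_1'/s_1+v'/2,\ vs_2'/s_2+v'/2)$ given by the holomorphic vector fields $v$, for which $Y$ is tangent. We call their complex linear combinations \emph{trivial}, and we claim that every admissible pair is trivial.

\emph{Separation of the modes.}
Subtracting multiples of the pairs given by $\pa_w$ and $w^2\pa_w$, we assume that $F$ is bounded at $0$ and $H$ is bounded at $\infty$. At $\infty$ we have $F=O(w^7)$, and since the third form has no residue there, $F=O(w^6)$. Likewise $H=O(w^{-6})$ at $0$. All these conditions are preserved by $w\mapsto e^{2\pi i/7}w$, by conjugation of the coefficients, and by
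\begin{equation}\label{swap}
(F(w),H(w))\mapsto(H(-1/w),F(-1/w)).
\end{equation}
It is therefore enough to consider
\[
F=\zeta^{q/7}\Phi(\zeta),\quad H=\zeta^{q/7-1}\Phi^*(-40/\zeta)\qquad (q=1,\dots,6),
\]
and $F=\Phi(\zeta)$, $H=\Phi^*(-40/\zeta)$ (the case $q=0$). Here $\Phi,\Phi^*$ are real rational functions, bounded at $\infty$, with at most simple poles at $4$ and at the roots $A,\bar A$ of $P$. The map~\eqref{swap} replaces $(q,\Phi,\Phi^*)$, for $q\geq1$, by $(7-q,\Phi^*,-40\Phi)$, up to a constant factor. Put $\omega=i\sqrt{15}$, so that $A=(15+7\omega)/2$, and write
\[
\Phi=c_0+\frac{4c_1}{\zeta-4}+\frac{xA}{\zeta-A}+\frac{\bar x\bar A}{\zeta-\bar A},\qquad x=x_1+\omega x_2,\qquad c_0,c_1,x_1,x_2\in\R .
\]
In the coordinate $t=\log(\zeta/A)$ one has, up to constant factors,
\[
s_1^2dw=\Big[\frac1{t^2}+\frac{4\omega-16}{49}-\frac1{12}+O(t)\Big]dt,\qquad
s_1s_2dw=\Big[\frac1t+\frac{2\omega-15}{70}+O(t)\Big]dt .
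\]
Moreover
\begin{gather}
\Phi=\frac xt+y+\Big(\frac{4\omega c_1+16\bar x}{49}+\frac x{12}\Big)t+O(t^2),\qquad
y=c_0-x_1+\frac{(1-\omega)c_1-\omega\bar x}{14},\notag\\
\Phi(-40/A)=c_0-\frac{9+\omega}{14}\,c_1-\frac{75+3\omega}{70}\,x-\frac67\,\bar x.\label{PhiB}
\end{gather}
Hence $Fs_1^2dw$ has no residue over $A$ if and only if
\begin{equation}\label{res1}
4\omega c_1+16\bar x+7qy+\big(\tfrac12q^2+4\omega-16\big)x=0 .
\end{equation}

\emph{The case $q=0$.}
Equation~\eqref{res1} says that $x_2=0$ and $c_1=-x_1$. So $\Phi$, and by~\eqref{swap} also $\Phi^*$, lies in a two--dimensional space. Subtracting multiples of $(1,-1)$ and of the pair given by $w\pa_w$, we may assume $H=0$. Since $Fs_1s_2dw$ has no residue over the root $-40/A$ of $Q$, we get $\Phi(-40/A)=0$. The coefficient of $\omega$ in~\eqref{PhiB} is now $x_1/35$. Thus $x_1=0$, then $c_0=0$, and $F=0$.

\emph{The case $1\leq q\leq6$.}
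Write $x_2=qx_3/10$. Solving~\eqref{res1} gives
\[
c_1=(8+q)x_2-x_1,\qquad c_0=\frac{15-q}{14}\Big(x_1+\frac{8+q}{10}\,x_3\Big).
\]
Substituting these values, we find
\begin{align*}
B_q&:=70y+(10q+2\omega-15)x=\big(5(q-3)+2\omega\big)x_1+\big(60-3q+\tfrac12q(q-11)\omega\big)x_3,\\
C_q&:=70\,\Phi(-40/A)=\big(-5(q+3)+2\omega\big)x_1+\big(60-28q-5q^2-\tfrac12q(q+11)\omega\big)x_3 .
\end{align*}
By~\eqref{swap}, the same formulas hold for $\Phi^*$, with $7-q$ in place of $q$ and with two unknowns $x_1^*,x_3^*$. The residues of $(F+H)s_1s_2dw$ over $A$ and over $-40/A$ vanish if and only if
\[
A\,B_q(x_1,x_3)+C_{7-q}(x_1^*,x_3^*)=0,\qquad -40\,C_q(x_1,x_3)+A\,B_{7-q}(x_1^*,x_3^*)=0 .
\]
Taking components in the basis $1,\omega$, we obtain four real equations for $(x_1,x_3,x_1^*,x_3^*)$. Their determinant is
\[
350000\;q^2(7-q)^2(88+7q-q^2)\neq0 .
\]
Hence $F=H=0$, and the claim is proved.

\emph{Conclusion.}
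Up to a tangent field and a constant vector, $Y$ is a real combination of the fields given by the pairs $(i/2,-i/2)$ and $(1/2,-1/2)$. The first one is $T_3$. The second one generates the L\'opez--Ros deformation~\cite{LR}. It is horizontal, with differential $s_1^2dw+\overline{s_2^2dw}$, so up to a constant it is odd under $I$. Since $uN$ is even under $I$, it is the normal part of a combination of $T_0,\dots,T_3$.
\end{proof}

\section{Deformation of the necks}
\label{sec:deform}

By a \emph{model} we mean either the cross--cap or the vertical catenoid of waist $1$. We denote it by $X$, and we denote by $a^0$ the vector of the logarithmic growths of its ends, so that $a^0=(1,-1)$ for the catenoid. The bounded Jacobi fields of $X$ are given by $T_l$, $0\leq l\leq\nu$, with $\nu=3$ for the cross--cap and $\nu=2$ for the catenoid (whose Gauss map has degree one).

Fix a large $R_0$, so that $\{r\geq R_0\}$ consists of the graphical ends, and call $\{r<R_0\}$ the \emph{core}. Fix a field of lines transversal to $X$ and vertical on the ends, and a smooth positive measure equal to $dx$ on the ends. A \emph{section} is a vector field along these lines, so on the ends it is a function. Given a section $\ph$, we define the section $\mH(\ph)$ by
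\begin{equation}\label{def H}
\frac d{ds}\Big|_{s=0}\Area(X+\ph+s\psi)=-\int\mH(\ph)\cdot\psi
\end{equation}
for all compactly supported sections $\psi$. Thus $X+\ph$ is minimal if and only if $\mH(\ph)=0$, and the linearizations of $\mH$ are elliptic and formally self--adjoint. If $T$ is a vector field along $X+\ph$, we denote by $\widehat T$ the section for which $T-\widehat T$ is tangent to $X+\ph$.

We fix smooth sections $Z_0,\dots,Z_\nu$, compactly supported in the core, such that $\int Z_l\cdot\widehat T_{l'}=\delta_{ll'}$ when $\ph=0$. For the catenoid we make all these choices equivariant under rotations. Let $\mY$ be the Banach space of sections of class $C^{0,1/2}$ that are $O(r^{-5/2})$. Let $\mX$ be the Banach space of sections of class $C^{2,1/2}$ that are equal to a constant plus $O(r^{-1/2})$ on each end. Here and below, decay is measured in the scale invariant H\"older norms.

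\begin{lemma}\label{lem:family}
For $a$ in a small neighborhood of $a^0$ in the hyperplane $\sum a_j=0$, there is a smooth family of minimal immersions $X_a=X+\ph_a$, with $\ph_{a^0}=0$ and $\int\ph_a\cdot Z_l=0$ for all $l$, whose ends are graphs
\[
z=a_j\log r+h_j(a)+O(r^{-1/2}).
\]
Moreover, with $J_a=D\mH(\ph_a)$ and with bounds uniform in $a$:

$(i)$ the map $(\psi,c)\mapsto\big(J_a\psi-\sum c_lZ_l,\ (\int\psi\cdot Z_l)_l\big)$ is an isomorphism from $\mX\times\R^{\nu+1}$ to $\mY\times\R^{\nu+1}$;

$(ii)$ along $X_a$, the matrix $\int Z_l\cdot\widehat T_{l'}$ is within $1/10$ of the identity in operator norm;

$(iii)$ there is $Y\in\mX$, tending to $1$ on every end, such that $J_aY=0$, $\int Y\cdot Z_0\geq\frac12$ and $\int Y\cdot Z_l=0$ for $l\geq1$.
\end{lemma}

\begin{proof}
We first prove $(i)$ for $a=a^0$. By conformal invariance, $J_{a^0}\psi=f$ is an equation for the operator $\Delta+|\nabla N|^2$ on the compactified surface. For $f\in\mY$ its right hand side is $O(|t|^{-3/2})$, in a conformal coordinate $t$ at a puncture. By the Fredholm alternative it has a bounded solution if and only if $\int f\cdot\widehat T_l=0$ for all $l$, and the solution is unique up to the $\widehat T_l$. The formula for the Newtonian potential shows that the solution is a constant plus $O(|t|^{1/2})$, so it belongs to $\mX$ by Schauder estimates. This gives $(i)$.

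We now let $\ph$ be the sum of $\psi\in\mX$ and of the functions $(a_j-a_j^0)\log r$, cut off so as to vanish on the core. On the ends $\mH$ is the minimal surface operator, whose nonlinear part is $O(r^{-4})$. So $\mH(\ph)\in\mY$ depends smoothly on $(a,\psi)$, and the implicit function theorem solves $\mH(\ph)=\sum c_lZ_l$, $\int\ph\cdot Z_l=0$. Properties $(i)$ and $(ii)$ hold by continuity.

By the first variation formula, $\int\mH(\ph)\cdot\widehat T_l$ is, up to sign, the flux of the Killing field $T_l$ through the circles of large radius $r$. This flux is $2\pi\sum a_j+O(r^{-1/2})$ for $l=0$, and it is $O(r^{-1/2})$ for $l\geq1$. Hence it vanishes, and $(ii)$ gives $c=0$. Smoothness, and the decay of all derivatives, follow by elliptic regularity. Finally, the sections $\widehat T_l$ lie in $\mX$ and in the kernel of $J_a$. On the ends $\widehat T_0=1$, while the others tend to zero. So $(iii)$ follows from $(ii)$.
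\end{proof}

For the catenoid, $X_a$ is rotationally symmetric by uniqueness. If $a=(q,-q)$, it is then a catenoid of waist $q$, and
\begin{equation}\label{cat}
h_1(a)-h_2(a)=2q\log(2/q).
\end{equation}

\section{Reduction to a finite dimensional problem}
\label{sec:reduction}

Let $\Sigma$ be a nondegenerate minimal sphere. Pulling back by the normal exponential map, we work on $\Sigma\times(-\e_0,\e_0)$ with a metric $dz^2+g_z$. Let $G$ be the Green function, $LG(\cdot,p)=2\pi\delta_p$. It is symmetric, $G-\log\dist$ is continuous on $\Sigma\times\Sigma$, and in normal coordinates at $p$
\begin{equation}\label{green}
G(x,p)=\log r+R(p)+O(r).
\end{equation}

A \emph{diagram} consists of finitely many copies of $\Sigma$ (the \emph{sheets}), finitely many models (the \emph{necks}, indexed by $b$), and an assignment of a sheet to each end $j$ of each neck. Let $\tau,\delta>0$ be small, and assume that there are at most $\tau^{-\delta}$ sheets and necks. The \emph{parameters} are, for each neck $b$, a point $p_b\in\Sigma$, a vector $a_b$ as in Lemma~\ref{lem:family} and, if $b$ is a cross--cap, an orthonormal frame at $p_b$. For an end $j$ of $b$ we write $p_j=p_b$ and $\alpha_j=\tau a_j$. We require
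\begin{equation}\label{separation}
\dist(p_j,p_{j'})>\tau^\delta\quad\text{whenever } j'\sim j,
\end{equation}
where $j'\sim j$ means that $j',j$ are distinct ends assigned to the same sheet. We set
\begin{equation}\label{def Lambda}
U_j=\alpha_jR(p_j)+\sum_{j'\sim j}\alpha_{j'}G(p_j,p_{j'}),\qquad
\Lambda_j=U_j+\alpha_j\log\tau-\tau h_j(a_b).
\end{equation}
Let $M$ be the closed surface obtained by removing from the sheets a disc around each $p_j$ and attaching there the truncated end $j$. This section is devoted to the following result.

\begin{proposition}\label{prop:reduction}
There exist $\delta,\tau_0>0$, independent of the diagram, such that for $\tau<\tau_0$ there is a $C^1$ function $\mF$ of the parameters with these properties.

$(i)$ $\big|\mF-\pi\sum_j(\alpha_j\Lambda_j-\frac12\alpha_j^2)\big|\leq\tau^{17/8}$.

$(ii)$ If only the vectors $a_b$ vary, then $\big|\dot\mF-2\pi\sum_j\Lambda_j\dot\alpha_j\big|\leq\tau^{9/8}\max|\dot\alpha_j|$.

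$(iii)$ Every critical point of $\mF$ gives a minimal immersion of $M$. As $\tau\to0$, its image converges to $\Sigma$, and the core of each neck, dilated by $1/\tau$, differs from that of $X_{a_b}$ by $o(1)$ in $C^2$.
\end{proposition}

In this section $A\lesssim B$ and $A=O(B)$ mean that $|A|\leq C\tau^{-C\delta}B$ for small $\tau$, with $C$ independent of $\tau$, $\delta$ and the diagram. In particular, the number of necks, $|\log\tau|$ and the inverse distances in~\eqref{separation} are all $\lesssim1$, and $\Lambda_j=O(\tau)$. Only finitely many such estimates occur, and $\delta$ is chosen so small that $C\delta<1/16$ in all of them.

\medskip

We begin by immersing $M$. Near $p_b$ we use the coordinates $(x,z)$, where $x$ are the normal coordinates given by the frame (for a catenoid, any frame will do). Let $z_b$ be the mean of $\Lambda_j$ over the ends of $b$, and put $D_j=z_b-\Lambda_j$. These numbers have zero sum on each neck. The end $j$ of $\tau X_{a_b}+z_be_3$ is the graph of
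\[
u_j=\alpha_j\log r+U_j+D_j+O(\tau^{3/2}r^{-1/2}).
\]
On each sheet let $U=\sum\alpha_jG(\cdot,p_j)$, summed over the ends assigned to it. Near $p_j$ we have $U=\alpha_j\log r+U_j+O(\tau r)$. Put $r_0=\tau^{1/2}$. Let $\chi$ be a fixed smooth function of $r/r_0$, equal to $1$ for $r\leq r_0$ and to $0$ for $r\geq2r_0$, and let $\chi_j$ be its copy on the end $j$. The number $\kappa=\int|\nabla\chi_j|^2dx$ does not depend on $\tau$.

We immerse $M$ as $\tau X_{a_b}+z_be_3$ for $r\leq r_0$, as the graph of $u=\chi u_j+(1-\chi)U$ on the annuli $r_0\leq r\leq2r_0$, and as the graph of $u=U$ on the rest of the sheets. On the annuli,
\begin{equation}\label{annulus}
u=\alpha_j\log r+U_j+D_j\chi_j+O(\tau^{5/4}).
\end{equation}
Denoting by $\Delta$ the Euclidean Laplacian in $x$, we deduce that
\begin{equation}\label{constraint error}
\int u\,\Delta\chi_j\,dx+\kappa D_j=2\pi\alpha_j+O(\tau^{5/4}).
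\end{equation}

The transversal lines of the necks extend to $M$ as the vertical lines. We use on $M$ the rescaled measures of the necks for $r\leq2r_0$, and the area of $\Sigma$ outside the discs $r\leq3r_0$, with an interpolation in between. The operator $\mH$ is defined as in~\eqref{def H}, with the area of the ambient metric, and $\mL=D\mH(0)$. On the neck $b$ we have the rescaled operator $J=\tau^{-2}J_{a_b}$, the sections $Z_{bl}=\tau^{-2}Z_l$ and the section $Y$ of Lemma~\ref{lem:family}.

Let $\rho=\tau$ on the cores. On each sheet, let $\rho$ be the minimum of $1$ and the distance from the points $p_j$ of that sheet. Around each point of $M$ take a ball of radius a small fixed multiple of $\rho$, and rescale it to unit size. We denote by $\|\ph\|$ the supremum of the $C^{2,1/2}$ norms of $\ph$ on these balls, and by $\|f\|_*$ the supremum of $\rho^2$ times the $C^{0,1/2}$ norms of $f$. Note that $\int|f|\lesssim\|f\|_*$. Operators are measured from $\|\cdot\|$ to $\|\cdot\|_*$.

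\begin{lemma}\label{lem:errors}
$(i)$ $\|\mH(0)-\sum D_j\Delta\chi_j\|_*\lesssim\tau^{5/4}$.

$(ii)$ $\mL=J+O(\tau)$ on the regions $r\leq2r_0$, and $\mL=L+O(\tau)$ outside the regions $r<r_0$.

$(iii)$ $D\mH(\ph)=\mL+O(\|\ph\|/\tau)$ for $\|\ph\|\leq\tau^{9/8}$.

$(iv)$ If there are $n$ sheets, then
\[
\Area(M)=n\Area(\Sigma)+\sum_j\Big(\pi\alpha_j\Lambda_j-\frac\pi2\alpha_j^2+\frac\kappa2D_j^2\Big)+O(\tau^{9/4}).
\]
\end{lemma}

\begin{proof}
On a core dilated by $1/\tau$, the ambient metric differs from the Euclidean one by $O(\tau)$ in $C^4$. On the rest of $M$, which is a graph of a function $u$, we have $\|u\|\lesssim\tau$ and $|\nabla u|\leq C$. Since $\Sigma$ is minimal, the area integrand of a graph is a smooth function of the form
\begin{equation}\label{integrand}
1+\tfrac12(|\nabla u|^2-Vu^2)+O\big(|u|^3+|u||\nabla u|^2+|\nabla u|^4\big).
\end{equation}
In normal coordinates it can also be written as
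\begin{equation}\label{integrand2}
\sqrt{1+|\nabla u|^2}+\beta(x,u)+\beta^{il}(x,u,\nabla u)\,\pa_iu\,\pa_lu,
\end{equation}
with smooth coefficients such that $\pa_u\beta=O(|u|)$ and $\beta^{il}=O(r^2+|u|)$.

Thus, for $r\leq r_0$, the operator $\mH$ differs from the Euclidean one by $O(\tau^2)$ in $\|\cdot\|_*$, and its linearization differs from $J$ by $O(\tau)$. Where $\rho\geq r_0$ we have $|\nabla u|^2\lesssim\tau$, so~\eqref{integrand} gives $\mH(0)=Lu+O(\tau^2)$ and $\mL=L+O(\tau)$. On the annuli both $L$ and $J$ are $\Delta+O(\tau)$. Since the necks are minimal in $\R^3$ and $LU=0$, we get $(i)$ from~\eqref{annulus}, and we get $(ii)$. Statement $(iii)$ holds because, on each rescaled ball, $\mH$ has uniformly smooth coefficients and the surface is moved by $\ph/\rho$.

We prove $(iv)$. Twice the area of a Euclidean minimal surface equals the flux of the position vector through its boundary. Hence the Euclidean area of the part $r\leq r_0$ of a neck is
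\[
\sum_j\Big(\pi r_0^2+\pi\alpha_j(\alpha_j\log r_0+U_j+D_j)-\frac\pi2\alpha_j^2\Big)+O(\tau^{9/4}).
\]
By~\eqref{integrand2}, passing to the ambient metric replaces $\pi r_0^2$ by the area of the disc $r\leq r_0$ of $\Sigma$, up to $O(\tau^3)$. On the rest of $M$, the remainder in~\eqref{integrand} has integral $O(\tau^3)$. There $u=U+\sum D_j\chi_j$, up to a term $O(\tau^{5/4})$ supported in the annuli. Integrating by parts, the quadratic term of~\eqref{integrand} contributes
\[
\sum_j\Big(-\pi\alpha_j(\alpha_j\log r_0+U_j)-2\pi\alpha_jD_j+\frac\kappa2D_j^2\Big)+O(\tau^{9/4}).
\]
We add the two expressions and use $\sum\alpha_jD_j=-\sum\alpha_j\Lambda_j$.
\end{proof}

Let $\Pi$ be the projection that subtracts from a vector $(d_j)$ its mean on each neck. We now study the linear problem.

\begin{lemma}\label{lem:linear}
Given $f$, $\lambda=\Pi\lambda$ and numbers $\lambda'_{bl}$, $l\geq1$, there is a unique triple $(\ph,d,c)$, with $d=\Pi d$, such that
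\begin{equation}\label{linear}
\begin{gathered}
\mL\ph-\sum_jd_j\Delta\chi_j-\sum_{b,\,l\geq1}c_{bl}Z_{bl}=f,\\
\Pi\Big(\int\ph\,\Delta\chi_j+\kappa d_j\Big)_j=\lambda,\qquad \int\ph\cdot Z_{bl}=\lambda'_{bl}\quad(l\geq1).
\end{gathered}
\end{equation}
It satisfies $\|\ph\|+|d|+|c|\lesssim\|f\|_*+|\lambda|+|\lambda'|$.
\end{lemma}

\begin{proof}
The problem is Fredholm of index zero. By a Neumann series it is enough to solve it, for data of norm one, with a solution $\lesssim1$ that is linear in the data, and with errors $\lesssim\tau^{1/4}$. We call such errors \emph{small}.

\emph{The sheets.} Let $\eta$ be a cutoff function at scale $\tau$, equal to $0$ on the cores and to $1$ outside the regions $r\leq2R_0\tau$. On each sheet let
\[
v=L^{-1}(\eta f)+\sum e_jG(\cdot,p_j),\qquad
2\pi e_j=\lambda_j+\frac1{n_b}\int\chi f\cdot Y-\int L^{-1}(\eta f)\,\Delta\chi_j .
\]
Here $b$ is the neck of the end $j$, the first integral is taken over that neck, and $n_b$ is its number of ends. The Green representation and Schauder estimates give $|e_j|\lesssim1$ and $\|v\|\lesssim1$ outside the cores. By~\eqref{green},
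\begin{equation}\label{flux v}
\int v\,\Delta\chi_j=\lambda_j+\frac1{n_b}\int\chi f\cdot Y+\text{small}.
\end{equation}

\emph{The necks.} On the neck $b$ put
\[
f_b=\chi\big[(1-\eta^2)f+\eta\Delta v-J(\eta v)\big].
\]
For $r\geq2R_0\tau$ we have $f_b=\chi(\Delta-J)v=O(\tau^2r^{-4})$. So $\tau^2f_b$, regarded on the model, has norm $\lesssim1$ in $\mY$. By Lemma~\ref{lem:family} we solve
\[
J\psi_b=f_b+\sum_{l\geq0}c_{bl}Z_{bl},\qquad\int\psi_b\cdot Z_{bl}=\lambda'_{bl}\quad(l\geq1),
\]
with $\psi_b$ and $c_{bl}$ of size $\lesssim1$. Adding to $\psi_b$ a multiple of $Y$, we arrange that its limits $d_j$ on the ends have zero sum. On the annuli, $\psi_b-d_j$ is small.

We claim that $c_{b0}$ is small. Testing the equation with $Y$ gives $c_{b0}\int Z_{b0}\cdot Y=-\int f_b\cdot Y$. For $r\leq2r_0$, the term $\eta\Delta v-\eta^2f=\eta(\Delta-L)v$ is small. Moreover
\[
\int\chi Y\cdot J(\eta v)=\int\eta v\,J(\chi Y)=\sum_j\int v\,\Delta\chi_j+\text{small}.
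\]
Hence $\int f_b\cdot Y=\int\chi f\cdot Y-\sum_j\int v\,\Delta\chi_j+\text{small}$, which is small by~\eqref{flux v}.

\emph{The sum.} Let $\ph=\eta v+\sum_b\chi\psi_b$. We use Lemma~\ref{lem:errors}$(ii)$ and omit small terms. For $r\leq r_0$ we get $\mL\ph=(1-\eta^2)f+\eta\Delta v+\sum c_{bl}Z_{bl}=f+\sum_{l\geq1}c_{bl}Z_{bl}$. On the annuli $\mL\ph=Lv+\Delta(\chi\psi_b)=f+d_j\Delta\chi_j$, and elsewhere $\mL\ph=Lv=f$. The second equation in~\eqref{linear} follows from~\eqref{flux v} and $\int\chi_j\Delta\chi_j=-\kappa$. The third one holds exactly.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Write $\mD=D+d$, with $d=\Pi d$, and $\tilde u=u+\ph$ on the annuli. Consider the system
\begin{equation}\label{nonlinear}
\begin{gathered}
\mH(\ph)=\sum_j\mD_j\Delta\chi_j+\sum_{b,\,l\geq1}c_{bl}Z_{bl},\\
\Pi\Big(\int\tilde u\,\Delta\chi_j+\kappa\mD_j\Big)_j=2\pi\alpha,\qquad\int\ph\cdot Z_{bl}=0\quad(l\geq1).
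\end{gathered}
\end{equation}
By Lemmas~\ref{lem:errors} and~\ref{lem:linear}, by~\eqref{constraint error} and by the contraction principle, it has a unique solution $(\ph,d,c)$ of norm at most $\tau^{9/8}$, and this solution is $O(\tau^{5/4})$. Locally in the parameters, the surfaces $M$ and all the objects attached to them can be smoothly identified. By the implicit function theorem, the solution is then a $C^1$ function of the parameters. We define
\[
\mF=\Area(M+\ph)-n\Area(\Sigma)-\frac\kappa2\sum_j\mD_j^2 .
\]
Since $\|\mH(s\ph)\|_*\lesssim\tau$ for $s\in[0,1]$, the areas of $M+\ph$ and of $M$ differ by $O(\tau^{9/4})$. So $(i)$ follows from Lemma~\ref{lem:errors}$(iv)$.

Let the parameters vary, and let $\Theta_b(x)$ be the velocity of the point of $\Sigma$ whose normal coordinates at $p_b$ are $x$. The derivative of $\Area(M+\ph)$ is $-\int\mH(\ph)\cdot\widehat T$, where $T$ is the velocity of $M+\ph$. By~\eqref{nonlinear}, only the annuli and the cores contribute. With dots denoting derivatives in the moving coordinates, $\widehat T=\dot{\tilde u}-\Theta_b\cdot\nabla\tilde u$ on the annuli, and $\widehat T=\tau\dot\ph_{a_b}+\dot\ph+\dot z_b\widehat T_0+\widehat\Theta_b$ on the cores. The sections $\dot\ph_{a_b}$ and $\dot\ph$ are orthogonal to $Z_{bl}$, $l\geq1$. The second equation in~\eqref{nonlinear} gives
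\[
\sum_j\mD_j\int\dot{\tilde u}\,\Delta\chi_j=\sum_j\mD_j\big(2\pi\dot\alpha_j-\kappa\dot\mD_j\big).
\]
Hence the terms containing $\dot\mD_j$ cancel in $\dot\mF$, and
\begin{equation}\label{dF}
\dot\mF=-2\pi\sum_j\mD_j\dot\alpha_j+\sum_j\mD_j\int(\Theta_b\cdot\nabla\tilde u)\,\Delta\chi_j
-\sum_{b,\,l\geq1}c_{bl}\int Z_{bl}\cdot\big(\dot z_b\widehat T_0+\widehat\Theta_b\big).
\end{equation}
If only the $a_b$ vary, then $\Theta_b=0$ and $|\dot z_b|\lesssim|\dot\alpha|$. Since $\sum D_j\dot\alpha_j=-\sum\Lambda_j\dot\alpha_j$, this proves $(ii)$. It also shows that, at a critical point,
\begin{equation}\label{D by c}
|\mD|\lesssim|c|.
\end{equation}

Next move a single point $p_b$ with velocity $e_1$ or $e_2$, with a parallel frame. Then $\Theta_b$ is $T_1+O(r)$ or $T_2+O(r)$, all the numbers $\dot z_{b'}$ are $O(\tau)$, and the second sum in~\eqref{dF} is $O(\tau^{1/2}|\mD|)$. If $b$ is a cross--cap, we can also rotate its frame with angular speed $1/\tau$. Then $\Theta_b$ is the field $T_3$ of the model, $\dot z_{b'}=0$, and the second sum vanishes because $\chi_j$ is radial. On the core, the tangent planes of $M+\ph$ differ from those of $X_{a_b}$ by $O(\tau^{1/4})$. By Lemma~\ref{lem:family}$(ii)$ we conclude that, at a critical point,
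\[
|c|\lesssim\tau^{1/2}|\mD|+\tau|c| .
\]
Together with~\eqref{D by c}, this gives $c=0$ and $\mD=0$. So $M+\ph$ is a minimal immersion, and the rest of $(iii)$ follows from $\|\ph\|\leq\tau^{9/8}$.
\end{proof}

\section{Analysis of a large number of catenoids}
\label{sec:stars}

From now on $\Sigma$ is also unstable. Let
\[
\gamma=\max_\mu\iint G\,d\mu\,d\mu,
\]
where $\mu$ ranges over the probability measures on $\Sigma$. The maximum is attained because $G$ is upper semicontinuous and bounded above. Taking as density the positive eigenfunction of $L$, we see that $\gamma>0$. This is the only place where instability is used.

A \emph{configuration} consists of $m$ distinct points $p_i\in\Sigma$ and $m$ numbers $x_i>0$ with $\sum x_i^2=m$. Its \emph{energy} and its \emph{potential} are
\[
W=\frac1m\Big[\sum_{i\neq l}x_ix_lG(p_i,p_l)+\sum_ix_i^2\big(\log x_i^2+\tilde R(p_i)\big)\Big],\qquad
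u(p)=\frac1m\sum_ix_iG(p,p_i),
\]
where $\tilde R=2R-1-\log4$. Let $W_m$ be the supremum of $W$. The symbol $o(\cdot)$ refers to $m\to\infty$, and it is uniform over the configurations under consideration. The next lemma adapts the classical arguments on Fekete points (see~\cite{ST}).

\begin{lemma}\label{lem:fekete}
One has $W_m=\gamma m+o(m)$. If $W\geq W_m-C$ for a fixed $C$, then $\max u=\gamma+o(1)$, and the bound $u\leq\gamma+o(1)$ remains true after deleting any one or two terms from the sum defining $u$.
\end{lemma}

\begin{proof}
Let $\mu$ be any maximizer, and let $u^\mu=\int G(\cdot,p)\,d\mu(p)$. Comparing $\mu$ with $(1-s)\mu+s\sigma$, where $\sigma$ is a smooth probability measure and $s\to0$, we get $u^\mu\leq\gamma$ almost everywhere. In isothermal coordinates $G$ is the sum of $\log|x-x'|$, which is subharmonic, and of a continuous function. So $u^\mu(p)$ is at most the lower limit of its averages on small discs around $p$. Since $\int u^\mu d\mu=\gamma$, it follows that
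\begin{equation}\label{frostman}
\sup u^\mu=\operatorname{ess\,sup}u^\mu=\gamma .
\end{equation}

Take $x_i=1$ and choose the points independently with law $\mu$. The mean of $W$ is at least $(m-1)\gamma-\max|\tilde R|$, which bounds $W_m$ from below. Conversely, take a sequence of configurations with $W\geq W_m-C$. The measures $\mu_m=\frac1m\sum x_i\delta_{p_i}$ have mass at most $1$. Let $\mu$ be the limit of a subsequence, and let $G_T=\max\{G,-T\}$, which is continuous. Since $x_i^2\leq m$,
\[
\frac Wm\leq\iint G_T\,d\mu_m\,d\mu_m+\frac{T+\log m+\max|\tilde R|}m .
\]
Letting $m\to\infty$ and then $T\to\infty$, we get $\gamma\leq\limsup W/m\leq\iint G\,d\mu\,d\mu\leq\gamma\,\mu(\Sigma)^2$. Hence $W_m/m\to\gamma$, and $\mu$ is a maximizing probability measure.

Even after deleting two terms, $u\leq\int G_T(\cdot,p)\,d\mu_m(p)+2T/\sqrt m$. The right hand side converges uniformly to $\int G_T(\cdot,p)\,d\mu(p)$. As $T\to\infty$ these continuous functions decrease to $u^\mu$, so their maxima tend to $\gamma$ by~\eqref{frostman}. This gives the upper bounds. Finally, $\max u\geq\int u\,d\sigma\to\int u^\mu d\sigma$ for every smooth probability measure $\sigma$, and~\eqref{frostman} gives the lower bound.
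\end{proof}

\begin{lemma}\label{lem:separation}
Let $w=W_m-W\leq C$. Then $\gamma(x_i-1)^2\leq w+o(1)$ for all $i$. If $w\leq\gamma/5$, then for large $m$ one has $x_i\in[\frac12,\frac32]$ and
\[
G(p_i,p_l)\geq-(2w+o(1))\,m\qquad\forall i\neq l.
\]
\end{lemma}

\begin{proof}
Fix $i$, and let $u_i=\frac1m\sum_{l\neq i}x_lG(p_i,p_l)$. Remove $p_i$ and divide the other weights by $\lambda$, where $\lambda^2=(m-x_i^2)/(m-1)$. We obtain a configuration of $m-1$ points, with energy $W'$, and
\begin{equation}\label{remove}
W=\Big(1-\frac{x_i^2}m\Big)(W'+\log\lambda^2)+2x_iu_i+\frac{x_i^2}m\big(\log x_i^2+\tilde R(p_i)\big).
\end{equation}
We first apply~\eqref{remove} to an almost optimal configuration of $m-1$ points, to which we add a point of weight $1$ at the maximum of its potential. By Lemma~\ref{lem:fekete}, this gives $W_m\geq W_{m-1}+\gamma-o(1)$. For the given configuration, \eqref{remove} gives $W\leq W_{m-1}-\gamma x_i^2+2x_iu_i+o(1)(1+x_i^2)$. Subtracting,
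\[
\gamma(x_i-1)^2+2x_i(\gamma-u_i)\leq w+o(1)(1+x_i^2).
\]
Since $u_i\leq\gamma+o(1)$, the weight $x_i$ is bounded and the first claim follows. If $w\leq\gamma/5$, then $x_i\in[\frac12,\frac32]$, and therefore $u_i\geq\gamma-w-o(1)$. On the other hand, $u_i-x_lG(p_i,p_l)/m\leq\gamma+o(1)$ by Lemma~\ref{lem:fekete}. As $x_l\geq\frac12$, the last claim follows.
\end{proof}

\section{Existence of a critical point}
\label{sec:critical}

We now choose the diagram. A \emph{star} of sign $s=\pm1$ consists of a central sheet, $m$ other sheets (the \emph{leaves}) and $m$ catenoids. The $i$--th catenoid joins the central sheet to the $i$--th leaf, and its end on the central sheet is the one whose growth has sign $s$.

Take $k$ cross--caps, and write the growths of their ends as $a_j^0=2s_j$, with $s_j\in\{1,-1,0\}$. We assign each end with $s_j\neq0$ to the central sheet of a new star of sign $s_j$, and each flat end to a new sheet. We also select one positive star for each cross--cap. For $b=1,\dots,k-1$, we identify the first leaf of the $b$--th selected star with the second leaf of the next one, and we call this sheet a \emph{link}. The graph whose vertices are the sheets and the necks, and whose edges are the ends, is a tree. So $M$ is a connected sum of spheres and of $k$ projective planes, that is, $M=N_k$.

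We define $\tau$ by
\begin{equation}\label{def tau}
\log\tau^2=-W_m-1-2\gamma=-\gamma m+o(m).
\end{equation}
For large $m$ we have $\tau<\tau_0$, and there are fewer than $\tau^{-\delta}$ sheets and necks. In the star attached to the end $j$, we write the growth vector of the $i$--th catenoid as $t_jx_i(1,-1)$, where $t_j>0$ and $(x_i,p_i)$ is a configuration, with energy $W^j$ and potential $u^j$. The parameters then split into two groups. The first is $\xi=(t_j,a_b)$, where $a_b$ are the growth vectors of the cross--caps, and its dimension does not depend on $m$. The second, denoted by $y$, consists of the configurations and of the points and frames of the cross--caps. Points on the same sheet are required to be distinct, and the orientation of each frame is prescribed.

We introduce the \emph{deficits}
\[
w_j=W_m-W^j,\qquad w_j'=\gamma-u^j(p_b),\qquad w''=-\frac2m\,xx'G(p,p').
\]
The first two are defined for each star, $b$ being its cross--cap. The third is defined for each link, $(x,p)$ and $(x',p')$ being the data of its two catenoids. Let $\Omega(y)$ be the sum of all the deficits, and let $K=\{y:\Omega(y)\leq\e\}$, where $\e>0$ is small and independent of $m$.

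\begin{lemma}\label{lem:K}
If $\e$ is small and $m$ is large, then $K$ is compact. On $K$, each deficit lies in $[-o(1),\e+o(1)]$, one has $\gamma(x_i-1)^2\leq2\e$, and~\eqref{separation} holds. Moreover there is $y_0$ with $\Omega(y_0)=o(1)$.
\end{lemma}

\begin{proof}
Since $G$ is bounded above, all the deficits are bounded below independently of $m$. So $w_j\leq C$ on $K$. Then $w_j'\geq-o(1)$ by Lemma~\ref{lem:fekete}, and $w''\geq-o(1)$ because the weights are bounded by Lemma~\ref{lem:separation}. Hence each deficit is at most $\e+o(1)$, and Lemma~\ref{lem:separation} gives the bound on the weights.

We claim that $G\geq-3\e m$ for any two points on the same sheet. For two catenoids of a star this is Lemma~\ref{lem:separation}, and on a link it follows from the bound on $w''$. For a catenoid and a cross--cap, we delete the $i$--th term from $u^j(p_b)$, and Lemma~\ref{lem:fekete} gives $x_iG(p_b,p_i)/m\geq-w_j'-o(1)$. Thus all the distances are at least $e^{-4\e m}$, and $K$ is compact. By~\eqref{def tau}, condition~\eqref{separation} holds if $8\e<\gamma\delta$.

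To define $y_0$, we use in all the stars the same configuration, with $W\geq W_m-1/m$, and we put all the cross--caps at a maximum point of its potential. The deficits are $o(1)$ by Lemmas~\ref{lem:fekete} and~\ref{lem:separation}.
\end{proof}

Let $\xi^0$ be the point $t_j=1$, $a_b=a^0$. By Lemma~\ref{lem:K}, for small $\e$ the function $\mF$ is defined for $\xi$ in a fixed neighborhood of $\xi^0$ and for $y$ near $K$.

\begin{lemma}\label{lem:expansion}
For $y\in K$ and $\xi$ near $\xi^0$,
\begin{equation}\label{expansion}
\frac{\mF}{\pi m\tau^2}=\Psi(\xi)-\sum_{\rm stars}\big(t_j^2w_j+2a_js_jt_jw_j'\big)-\sum_{\rm links}tt'w''+o(1),
\end{equation}
where $t,t'$ are the factors $t_j$ of the two stars sharing the link, and
\[
\Psi(\xi)=\sum_{\rm stars}\big[t_j^2(\log t_j^2-1-2\gamma)+2\gamma a_js_jt_j\big]-\frac\gamma2\sum_{b=1}^k|a_b|^2 .
\]
The gradient in $\xi$ of the remainder is also $o(1)$.
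\end{lemma}

\begin{proof}
We compute $E=\sum(\alpha_j\Lambda_j-\frac12\alpha_j^2)$ from~\eqref{def Lambda}. By~\eqref{cat}, the terms that involve only the catenoid at $p_i$, whose growth is $q=t_jx_i$, add up to $\tau^2q^2(\log q^2+\log\tau^2+\tilde R(p_i))$. Including the interactions between its catenoids, a star contributes
\[
m\tau^2t_j^2(\log t_j^2+\log\tau^2+W^j)=m\tau^2t_j^2(\log t_j^2-1-2\gamma-w_j).
\]
Its interaction with the cross--cap is $2m\tau^2a_js_jt_j(\gamma-w_j')$, and the interaction on a link is $-m\tau^2tt'w''$. The terms that involve only a cross--cap add up to $\tau^2|a_b|^2\log\tau$, plus $\tau^2$ times a function of $a_b$ which is bounded in $C^1$. Now~\eqref{expansion} follows from~\eqref{def tau} and Proposition~\ref{prop:reduction}$(i)$.

By the symmetry of $G$ and by~\eqref{cat}, when $\xi$ varies we have $\dot E=2\sum\Lambda_j\dot\alpha_j$, up to terms coming from the functions $h_j$ and from $-\frac12\alpha_j^2$ on the $k$ cross--caps, which are at most $C\tau^2|\dot\xi|$. The last claim then follows from Proposition~\ref{prop:reduction}$(ii)$.
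\end{proof}

\begin{lemma}\label{lem:normal form}
There are smooth coordinates $(\xi_+,\xi_-)$ centered at $\xi^0$, with $\dim\xi_+\geq1$, in which
\[
\Psi=\Psi(\xi^0)+|\xi_+|^2-S(\xi_-),
\]
where $S$ is the sum of a second or a fourth power of each coordinate of $\xi_-$.
\end{lemma}

\begin{proof}
It is enough to treat the variables of one cross--cap. Let $st\in\R^{15}$ be the vector with entries $s_jt_j$, the entry of the flat end being zero, and write $a=2\Pi(st)+a'$. Since $|\Pi(st)|^2=\sum t_j^2-\frac1{15}(\sum s_jt_j)^2$,
\[
\Psi=-\frac\gamma2|a'|^2+\sum_jt_j^2(\log t_j^2-1)-\frac{2\gamma}{15}\Big(\sum_js_jt_j\Big)^2 .
\]
The point $a'=0$, $t_j=1$ is critical. The Hessian in $t$ has the eigenvalue $4$ on $s^\perp$, and the eigenvalue $4(1-\frac{14}{15}\gamma)$ in the direction $s$. If $\gamma\neq\frac{15}{14}$, we apply the Morse lemma.

If $\gamma=\frac{15}{14}$, we apply the Morse lemma with the parameter $\sigma=\frac1{14}\sum s_jt_j$, and it remains to compute the local minimum in $t$ for $a'=0$ and fixed small $\sigma$. By symmetry it is attained at $t_j=1+\theta+s_j\sigma$ for some $\theta$. There
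\[
\Psi=-14+7\big(4\theta^2+4\theta\sigma^2-\tfrac13\sigma^4\big)+O\big(|\theta|^3+\theta^2\sigma^2+|\sigma|^5\big),
\]
so the minimum is $-14-\frac{28}3\sigma^4+O(|\sigma|^5)$. A change of the variable $\sigma$ concludes the proof.
\end{proof}

\begin{lemma}\label{lem:critical}
If $\e$ is small and $m$ is large, then $\mF$ has a critical point.
\end{lemma}

\begin{proof}
We use Wa\.zewski's retraction argument~\cite{Wa}. Let
\[
f=\frac{\mF}{\pi m\tau^2}-\Psi(\xi^0),\qquad B=\{|\xi_+|\leq\e^{2/3}\},\qquad K'=\{S(\xi_-)\leq\e\}\times K .
\]
On $B\times K'$, the coefficients $t_j^2$, $2a_js_jt_j$, $tt'$ in~\eqref{expansion} lie in $[\frac12,5]$ and have bounded derivatives. By Lemmas~\ref{lem:K}, \ref{lem:expansion} and~\ref{lem:normal form},
\begin{align}
\xi_+\cdot\pa_{\xi_+}f&\geq2\e^{4/3}-C\e^{5/3}-o(1)>0&&\text{on }\pa B\times K',\label{b1}\\
f&\leq\e^{4/3}-\tfrac12\e+o(1)<-\tfrac14\e&&\text{on }B\times\pa K',\label{b2}\\
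f&\geq-o(1)>-\tfrac14\e&&\text{on }B\times\{(0,y_0)\}.\label{b3}
\end{align}
In~\eqref{b2} we used that either $S=\e$ or $\Omega=\e$ on $\pa K'$.

Assume that $f$ has no critical point in the compact set $B\times K'$. By~\eqref{b1} and a partition of unity, there is a smooth vector field along which $f$ has positive derivative on $B\times K'$, and which is equal to $\xi_+\cdot\pa_{\xi_+}$ near $\pa B\times K'$. Follow its trajectory from a point $(\xi_+,0,y_0)$, with $\xi_+\in B$. Since $f$ is bounded, the trajectory leaves $B\times K'$ in finite time. By~\eqref{b2} and~\eqref{b3} it cannot meet $B\times\pa K'$, so it reaches $\pa B\times K'$, and it crosses it transversally. The exit point thus depends continuously on $\xi_+$, and its first component defines a retraction of the ball $B$ onto $\pa B$. This is impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemma~\ref{lem:critical} and Proposition~\ref{prop:reduction}$(iii)$, for every large $m$ there is a minimal immersion of $N_k$. As $m\to\infty$ we have $\tau\to0$, so the images converge to $\Sigma$, while the maximal curvature is at least a constant times $1/\tau$. The $k$ M\"obius bands are the copies of a fixed M\"obius band in the core of the cross--cap. Reversing the orientation of a frame replaces the corresponding band by its mirror image.
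\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bumpy}]
By Haslhofer and Ketover~\cite{HK}, every bumpy metric on $S^3$ contains an embedded minimal two--sphere of Morse index one. It is nondegenerate, so Proposition~\ref{prop:main} applies. Since the curvatures are unbounded, infinitely many of the images are distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shrinker}]
The round sphere of radius $\sqrt2$ is minimal for the metric $e^{-|x|^2/2}|dx|^2$, and its Jacobi operator is a positive multiple of $\Delta+2$, where $\Delta$ is the Laplacian of this sphere. The eigenvalues of $-\Delta$ are $0,1,3,6,\dots$, so the sphere is unstable and nondegenerate. Proposition~\ref{prop:main} gives solutions of~\eqref{shrinker} defined on $N_k$ with unbounded curvatures, hence infinitely many non--congruent ones.

By Pinkall's theorem~\cite{Pi}, two immersions of a closed surface in $\R^3$ are regularly homotopic up to reparametrization if and only if their quadratic forms $H_1(N_k;\Z_2)\to\Z_4$ are isomorphic. These forms refine the intersection form. Their value on a one--sided simple curve is $\pm1$. It depends only on the regular homotopy class of the M\"obius band around the curve, and it changes sign under reflections of $\R^3$. Since $H_1(N_k;\Z_2)$ has a basis of $k$ disjoint one--sided curves, the class of an immersion is determined by $k$ signs. The core curves of the $k$ bands in Proposition~\ref{prop:main} form such a basis, and their signs can be prescribed.
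\end{proof}

\end{document}
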